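\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}

\title[Thurston's theorem in higher dimension]{Postcritically finite endomorphisms: Thurston's characterization in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a continuous branched self-covering of $\mathbb{P}^N$ which is ramified over a forward invariant algebraic hypersurface containing the coordinate hyperplanes. Assume that $F$ is expanding and has bounded ramification. Apart from the classical Euclidean exception, we prove that $F$ is topologically conjugate to a holomorphic endomorphism if and only if finitely many return maps on $2$-spheres have no Thurston obstruction. The conjugacy is unique, and it is the limit of a pullback iteration. This iteration converges to a postcritically finite endomorphism even when $F$ is not expanding.
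\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $N\geq 1$, and let $H_i=\{x_i=0\}$, $0\leq i\leq N$, be the coordinate hyperplanes of $\bP^N$. A holomorphic endomorphism of $\bP^N$ is \emph{postcritically finite}, or \emph{PCF}, when the forward images of its critical locus fill a hypersurface. We study the topological counterpart of these maps. A \emph{Thurston map of $\bP^N$} is a continuous map $F:\bP^N\to\bP^N$ with finite fibers, together with an algebraic hypersurface $D$, such that
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $F(D)\subset D$, and $F$ is a covering map over $U:=\bP^N\setminus D$;
\item $F$ acts on $H^2(\bP^N,\bZ)$ as multiplication by an integer $d\geq2$;
\item $D$ contains $H_0,\ldots,H_N$.
\end{enumerate}
For $N=1$ this is the usual notion, with $0$ and $\infty$ marked. We say that $F$ is \emph{realized} if there is a homeomorphism $\psi$ of $\bP^N$ such that $\psi\circ F\circ\psi^{-1}$ is holomorphic and $\psi(D)$ is algebraic. The condition on $\psi(D)$ is automatic when $D$ is the postcritical set of $F$.

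The map $F$ has \emph{bounded ramification} if the local degrees of its iterates are uniformly bounded. It is \emph{expanding} if there are $\varepsilon>0$ and a sequence $\varepsilon_k\to0$ such that every connected set whose image under $F^k$ has diameter at most $\varepsilon$ has diameter less than $\varepsilon_k$.

The sets $F^{-k}(D)$ are homeomorphic to algebraic hypersurfaces. By intersecting their irreducible components one obtains sets of real dimension two. We will see that these are preperiodic and fall into finitely many cycles. On the normalization of a member of such a cycle, the first return of $F$ is either a covering of a torus or a Thurston map of a sphere. We call these maps the \emph{return maps} of $F$. A return map is \emph{Euclidean} if it acts on a torus or has orbifold $(2,2,2,2)$. It is \emph{unobstructed} if it has no Thurston obstruction relative to any finite invariant marked set.

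Thurston's theorem states that \emph{a non-Euclidean Thurston map of the sphere is equivalent to a rational map if and only if it has no obstruction} \cite{DH}. For expanding maps with bounded ramification, the equivalence can be taken to be a conjugacy \cite{BM}. We show that this last statement holds in every dimension, and that no new obstruction appears.

\begin{mainthm}\label{main:conj}
Let $F$ be an expanding Thurston map of $\bP^N$ with bounded ramification and with no Euclidean return map. Then $F$ is realized if and only if its return maps are unobstructed. The conjugacy is unique up to postcomposition with projective transformations and complex conjugation.
\end{mainthm}

Thus \emph{the existence of an invariant complex structure on a manifold of real dimension $2N$ is decided by systems of simple closed curves on finitely many spheres}. The return maps in Theorem~\ref{main:conj} are themselves expanding, so by \cite{BM} it suffices to test each of them relative to its own postcritical set.

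The study of PCF endomorphisms in several variables began with Forn\ae ss--Sibony \cite{FS} and Ueda \cite{Ueda}. Their dynamics is now well understood. Sun--Zhao \cite{SZ} proved that the Fatou set consists of superattracting basins and attached an algebraic core to each periodic point. Le \cite{Le} proved that every multiplier is zero or repelling, and Dupuy--Levy--Tucker--Wang \cite{DLTW} showed that these maps are PCF all the way down. Much less is known about which maps exist. Koch \cite{Koch} constructed many examples from Teichm\"uller theory, Gauthier--Taflin--Vigny \cite{GTV} showed that PCF maps are not Zariski dense, and Sun--Zhao point to a classification as the eventual goal. In one variable, classification results rest on Thurston's theorem. Expanding branched coverings of higher dimensional manifolds were studied by Ha\"{\i}ssinsky--Pilgrim \cite{HP} and Li--Pankka--Zheng \cite{LPZ}, in connection with quasiregular maps. We have not found a criterion for holomorphic realization with $N\geq2$ in the literature.

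As in one variable, we pull back the complex structure by $F^n$. The result is again a projective space (Lemma~\ref{lem:pullback}). Hence there are homeomorphisms $\phi_n$ of $\bP^N$ preserving each $H_i$, and holomorphic endomorphisms $f_n$ of degree $d$, such that
\begin{equation}\label{eq:iteration}
\phi_n\circ F=f_n\circ\phi_{n+1}.
\end{equation}
Each $\phi_n$ is defined up to a diagonal matrix. Our second result is the convergence of this iteration. Call $F$ \emph{separated} if every finite subset of $\bP^N$ is disjoint from some irreducible component of some $F^{-k}(D)$. Bounded ramification implies this property, but a separated map may have periodic critical points.

\begin{mainthm}\label{main:iter}
Let $N\geq2$, and let $F$ be a separated Thurston map of $\bP^N$ whose return maps are non-Euclidean and unobstructed. For a suitable choice of the diagonal matrices, the following hold.
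\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(\S\ref{subsec:limit})} The maps $f_n$ converge to a PCF endomorphism $f$ of degree $d$.
\item \textup{(\S\ref{subsec:uniform})} If $F$ has bounded ramification, then the homeomorphisms $\phi_n$ converge uniformly to a surjection $\phi$ with connected fibers, and $\phi\circ F=f\circ\phi$.
\end{enumerate}
\end{mainthm}

Part (ii) extends the semiconjugacy theorem of Rees and Shishikura \cite{Rees,Shi}. The hypotheses have a real cost. Condition (T3) is a normalization for $N=1$ and a restriction for $N\geq2$, although it holds for the maps of \cite{FS,Koch} and for symmetric products. We do not treat non-algebraic postcritical sets, and for non-expanding $F$ we do not prove that $F$ and $f$ are conjugate up to isotopy.

The classical proof uses the contraction of the Teichm\"uller metric and the collar lemma. Neither is available for hypersurfaces of $\bP^N$, so we use Teichm\"uller theory only on curves. A ratio of equations of two components of $F^{-k}(D)$ is determined on a curve, up to a constant, by its zeros and poles. A N\'eron--Severi argument shows that the curves remain connected after finitely many hypersurfaces are removed, and this makes the constants compatible. The equations therefore converge at all the intersection points. We prove that these points remain Zariski dense in the limit, which forces the equations themselves to converge. Resultants show that the limit map has no indeterminacy. Finally, Zariski's theorem on line sections lets us replace paths in $\bP^N$ by paths in the curves, where the homeomorphisms $\phi_n$ are under control.

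Section~\ref{sec:prep} sets up the iteration and the return maps. Section~\ref{sec:vertices} proves the convergence of the maps $f_n$. In Section~\ref{sec:expansion} we show that the limit is expanding, by Ueda's method. Section~\ref{sec:conjugacy} proves the convergence of the maps $\phi_n$ and completes the proof of Theorem~\ref{main:conj}. Section~\ref{sec:examples} gives examples.

\section{Preparation}\label{sec:prep}

\subsection{Notation and terminology}

From now on $N\geq2$, and $F$ is a Thurston map of $\bP^N$. Distances are Fubini--Study distances, and $h\in H^2(\bP^N,\bZ)$ is the hyperplane class. The irreducible components of a pure dimensional projective variety are determined by its topology: they are the closures of the connected components of the locus where it is a topological manifold.

Let $G$ be a Thurston map of a sphere, and let $S$ be a finite set containing its critical values with $G(S)\subset S$. A \emph{Thurston obstruction} relative to $S$ is a $G$-stable multicurve in the complement of $S$ whose transition matrix has spectral radius at least one. We use obstructions only through the following theorem.

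\begin{thm}[Thurston; see \cite{DH}, and \cite{BCT} for marked sets]\label{thm:thurston}
Assume that $G$ is not Euclidean. Then $G$ has no obstruction relative to $S$ if and only if it is equivalent, relative to $S$, to a rational map. In that case the pullback map on the Teichm\"uller space of the sphere marked by $S$ has a unique fixed point, and every orbit converges to it.
\end{thm}

\subsection{The pullback iteration}

Let $X_0$ be $\bP^N$ with its usual complex structure. Since $F^n$ has finite fibers, $F^{-n}(D)$ has topological dimension at most $2N-2$. It is therefore nowhere dense and does not locally disconnect $\bP^N$. Hence $F^n$ is the Fox completion \cite{Fox} of the covering $F^{-n}(U)\to U$. By Grauert--Remmert \cite{GR}, the topological space $\bP^N$ carries a unique structure $X_n$ of normal projective variety for which $F^n:X_n\to X_0$ is a finite morphism. Then $F:X_{n+1}\to X_n$ is also a finite morphism.

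The class $h$ is ample on $X_n$, because $d^nh=(F^n)^*h$. The complex orientation of an irreducible subvariety of $X_n$ is thus the one for which its degree with respect to $h$ is positive. In particular, if a subset is algebraic in several $X_n$, then its orientation and its degree do not depend on $n$.

\begin{lem}\label{lem:pullback}
The set $F^{-k}(D)$ is algebraic in $X_n$ for $n\geq k$. There is an isomorphism $\phi_n:X_n\to\bP^N$ which maps each $H_i$ onto itself.
\end{lem}

\begin{proof}
Let $A$ be a component of $D\subset X_0$. It lies in the hypersurface $T=F^{-n}(D)$ of $X_n$. Remove the singular sets of $A$ and of $T$, which have real codimension at least two. By invariance of domain, what remains of $A$ is open and closed in what remains of $T$. Hence $A$ is a component of $T$. So $D$ is algebraic in every $X_n$, and $F^{-k}(D)$ is the preimage of $D\subset X_{n-k}$.

Write $X=X_n$. This is a topological manifold, and its singular set has real codimension at least four. By duality, $H^i(X_{\rm reg},\bZ)=H^i(\bP^N,\bZ)$ for $i\leq2$. Let $\widetilde X$ be a resolution which is an isomorphism over $X_{\rm reg}$. Then $H^1(\widetilde X,\bZ)=0$, so line bundles on $\widetilde X$ are determined by their Chern classes. A class in $H^2(\widetilde X,\bZ)$ which vanishes on $X_{\rm reg}$ is a combination of exceptional divisors. It follows that homologous Weil divisors of $X$ are linearly equivalent.

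Thus $H_0,\ldots,H_N$ are linearly equivalent prime divisors of $X$ with no common point. They define a morphism to $\bP^N$. It is finite because $h$ is ample, and it has degree $h^N=1$. It is therefore an isomorphism.
\end{proof}

We define $f_n$ by \eqref{eq:iteration} and put $f_{n,k}:=f_n\circ\cdots\circ f_{n+k-1}$.

\subsection{Strata and return maps}

A \emph{special hypersurface} is an irreducible component of some $F^{-k}(D)$. We define \emph{strata} recursively. The space $\bP^N$ is a stratum. If $Z$ is a stratum and $B$ is a special hypersurface not containing $Z$, then each irreducible component of $Z\cap B$ is a stratum, obtained by \emph{cutting} $Z$ with $B$. A stratum of dimension zero is a \emph{vertex}. A \emph{special curve} is the image of a one dimensional stratum under some $F^j$, $j\geq0$. All these subsets of $\bP^N$ are defined topologically, and each is algebraic in $X_n$ for large $n$.

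For holomorphic maps, the next lemma is close to \cite[Lem.~2.3.2]{SZ} and \cite{DLTW}. Whitney stratifications are used for the same purpose in \cite{Le}.

\begin{lem}\label{lem:strata}
Every stratum is preperiodic, and only finitely many special curves are periodic. If $\Gamma$ is a finite union of special curves, then there is a finite set $S_\Gamma$ of preperiodic points such that $\Gamma\setminus S_\Gamma$ is a topological surface over which every $F^j$ is a covering.
\end{lem}

\begin{proof}
Fix an algebraic Whitney stratification of $(X_0,D)$, and call its connected members \emph{pieces}. A \emph{$k$-piece} is a connected component of the preimage of a piece under $F^k$. The pair $(X_0,D)$ is locally a topological product along each piece \cite[Part~I, Ch.~1]{GM}, and this product structure lifts to Fox completions. Hence $F^k$ maps each $k$-piece onto a piece by a covering, and the closure of a $k$-piece is an irreducible subvariety of $X_k$ which is a union of $k$-pieces.

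The components of $F^{-k}(D)$ are closures of $k$-pieces, and $F^{-k}(D)$ increases with $k$. So every stratum, and every special curve, is the closure of a $k$-piece for all large $k$. Its image under $F^k$ is then the closure of one of finitely many pieces. This proves the first assertion.

Let $S_\Gamma$ be the set of points near which $\Gamma$ is not a surface, or near which some $F^j$ is not a covering over $\Gamma$. Let $k$ be large. If $x\in\Gamma$ and $F^k(x)$ lies in a one dimensional piece, then $\Gamma$ coincides near $x$ with a $k$-piece, and so $x\notin S_\Gamma$. Thus $F^k(S_\Gamma)$ lies in the finite set of zero dimensional pieces for all large $k$.
\end{proof}

For a special curve $C$, let $\widehat C$ be the oriented surface underlying its normalization, and let $J_n$ be the complex structure induced on it by $X_n$. A point of $\widehat C$ is called preperiodic if its image in $\bP^N$ is. If $C$ has period $p$, then $F^p$ induces a self-map $G$ of $\widehat C$ of degree $d^p$, which is holomorphic from $J_{n+p}$ to $J_n$. Hence $\widehat C$ is a sphere or a torus. The critical values of all the iterates of $G$ lie over $S_C$. These maps $G$ are the return maps of $F$.

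\subsection{Convergence on curves}

Until \S\ref{subsec:proof} we assume that the return maps are non-Euclidean and unobstructed. For a special hypersurface $B$ and large $n$, let $P_{B,n}$ be a reduced homogeneous equation of $\phi_n(B)$. For two special hypersurfaces $B,B'$, consider the rational function on $X_n$
\[
u_n=u_n^{B,B'}:=\frac{P_{B,n}^{\deg B'}}{P_{B',n}^{\deg B}}\circ\phi_n.
\]

\begin{lem}\label{lem:curves}
Let $C$ be a one dimensional stratum, and let $S\subset\widehat C$ be a finite set of preperiodic points.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There are a complex structure $J$ on $\widehat C$ and homeomorphisms $q_n$, isotopic to the identity relative to $S$, which are quasiconformal from $J$ to $J_n$ with dilatation tending to one.
\item Suppose that $C\not\subset B\cup B'$, and that $S$ contains the points over $B\cup B'$ and another point $z$. Then $u_n\circ q_n/u_n(z)$ converges uniformly to a meromorphic function on $(\widehat C,J)$ with the same divisor as $u_n$.
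\end{enumerate}
\end{lem}

\begin{proof}
Choose $j$ so that $C'=F^j(C)$ is periodic, with period $p$. By Lemma~\ref{lem:strata} there is a finite set $S'\subset\widehat{C'}$, invariant under the return map, which contains $F^j(S)$ and the points over $S_{C'}$. By Theorem~\ref{thm:thurston}, the structures $J_n$ on $(\widehat{C'},S')$ converge in Teichm\"uller space along each residue class modulo $p$, and always to the same fixed point. Pulling back by $F^j$ gives (i).

The class of $u_n$ in $H^1(\bP^N\setminus(B\cup B'),\bZ)$ is determined by its values on meridians. So the orders of $u_n$ on $\widehat C$, which are winding numbers, do not depend on $n$. A meromorphic function is determined by its divisor and one value, and it depends continuously on the marked Riemann surface. This gives (ii).
\end{proof}

\section{Vertices, density and the limit endomorphism}\label{sec:vertices}

In this section we pass from curves to the ambient space and prove Theorem~\ref{main:iter}(i).

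\subsection{Connectedness}

\begin{lem}\label{lem:separated}
If $F$ has bounded ramification, then $F$ is separated.
\end{lem}

\begin{proof}
Let $M$ bound the local degrees. The number of branches of $F^{-k}(D)$ at $x$ is at most $M$ times the number of branches of $D$ at $F^k(x)$. So each point lies on finitely many special hypersurfaces. The reduced degree of $F^{-k}(D)$ is at least $d^k\deg D/M$, so there are infinitely many special hypersurfaces.
\end{proof}

For the rest of this section $F$ is separated. Given finitely many strata, we can choose a point on each and so find a special hypersurface which contains none of them. Two vertices are \emph{adjacent} if they lie on a common one dimensional stratum.

\begin{prop}\label{prop:connected}
Let $\Theta$ be a finite, possibly empty, union of special hypersurfaces. Any two vertices outside $\Theta$ are joined by a chain of adjacent vertices outside $\Theta$.
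\end{prop}

\begin{proof}
Call two vertices outside $\Theta$ equivalent if they are joined by such a chain. For a stratum $Z\not\subset\Theta$, let $\cV(Z)$ be the set of vertices outside $\Theta$ obtained from $Z$ by successive cuts. This set is nonempty: at each step we can cut with a hypersurface containing no component of the intersection with $\Theta$. We prove by induction on $m=\dim Z$ that $\cV(Z)$ lies in one class. This is clear for $m\leq1$, and the case $Z=\bP^N$ is the proposition.

Let $m\geq2$. If $Z'\not\subset\Theta$ is obtained from $Z$ by one cut, call the class of $\cV(Z')$ the \emph{color} of $Z'$. We must show that there is only one color. Suppose that $Z_1$ and $Z_2$, obtained by cutting with $B_1$ and $B_2$, have different colors.

Surfaces of degree $\deg Z$ in $\bP^N$ form a bounded family. So there is an integer $\rho$ which bounds, on their normalizations, the rank of the group of Weil divisors modulo numerical equivalence. Here we use Mumford's intersection product \cite{Mum}. Choose special hypersurfaces $A_0,\ldots,A_\rho$ successively, so that $A_i$ contains no stratum obtained from $Z$ by cuts with $B_1,B_2,A_0,\ldots,A_{i-1}$ and the components of $\Theta$. In particular, no component of $Z\cap A_i$ lies in $\Theta$.

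Let $Z''$ be a component of $Z\cap A_i$. Let $Z'$ be $Z_1$, $Z_2$, or a component of $Z\cap A_j$ with $j<i$. We claim that
\begin{equation}\label{eq:color}
\dim(Z'\cap Z'')=m-2\quad\Longrightarrow\quad Z'\text{ and }Z''\text{ have the same color.}
\end{equation}
Indeed, neither of $Z',Z''$ lies in the hypersurface used to cut the other. So a component $T$ of $Z'\cap Z''$ of dimension $m-2$ is obtained by one cut from each of them. If $T$ were in $\Theta$, it would be obtained by cutting $Z'$ with a component of $\Theta$, contrary to the choice of $A_i$. Hence $\emptyset\neq\cV(T)\subset\cV(Z')\cap\cV(Z'')$, which proves \eqref{eq:color}. Since $A_i$ meets $Z_1$ and $Z_2$, both of their colors occur among the components of $Z\cap A_i$.

Now fix a large $n$, and let $Y$ be the normalization of a general two dimensional linear section of $Z$ in $X_n\simeq\bP^N$. It is irreducible by Bertini's theorem. Write the pullback of $A_i$ to $Y$ as $E_i+E_i'$, where $E_i$ comes from the components having the color of $Z_1$ and $E_i'$ comes from the others. Both are nonzero, and they have no common component. An ample divisor is connected, so $E_i\cdot E_i'>0$. For $i\neq j$, the divisors $E_i$ and $E_j'$ are disjoint by \eqref{eq:color}, because the linear section misses any given subvariety of $Z$ of dimension less than $m-2$. The matrix $(E_i\cdot E_j')$ therefore has rank $\rho+1$. This contradicts the choice of $\rho$.
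\end{proof}

\subsection{Density of the limit vertices}

For a coordinate subspace $Z$ of dimension $m$, let $\cW(Z)$ be the union of all the \emph{finite} sets $Z\cap B_1\cap\cdots\cap B_m$, where the $B_i$ are special hypersurfaces. Its elements are vertices. The set $\cW:=\cW(\bP^N)$ satisfies $F^{-1}(\cW)\subset\cW$. Fix $z_*\in\cW$ outside $\bigcup H_i$, and choose the diagonal matrices so that
\[
\phi_n(z_*)=[1:\cdots:1].
\]

\begin{lem}\label{lem:values}
For every vertex $z$, the points $\phi_n(z)$ converge to a point $\phi(z)$, which lies on $H_i$ only if $z$ does. The equations $P_{B,n}$ can be scaled so that, for every vertex $z\notin H_i$, the numbers $(P_{B,n}/x_i^{\deg B})(\phi_n(z))$ converge, with nonzero limit if $z\notin B$.
\end{lem}

\begin{proof}
Let $z,z'$ be vertices outside $B\cup B'$. If they are adjacent, then $u_n^{B,B'}(z)/u_n^{B,B'}(z')$ converges in $\bC^*$ by Lemma~\ref{lem:curves}. By Proposition~\ref{prop:connected} with $\Theta=B\cup B'$, the same holds without adjacency. Taking $(B,B')=(H_i,H_j)$ and $z'=z_*$ gives the first assertion. For the second, choose a vertex $z'$ outside $B\cup\bigcup H_i$, scale $P_{B,n}$ so that $P_{B,n}/x_0^{\deg B}$ equals $1$ at $\phi_n(z')$, and take $B'=H_i$.
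\end{proof}

We keep this scaling, with $P_{H_i,n}=x_i$. Let $C$ be a one dimensional stratum. In Lemma~\ref{lem:curves}, let $S$ contain the points over those $H_i$ which do not contain $C$, and a point over a vertex outside them. Then
\begin{equation}\label{eq:nu}
\phi_n\circ q_n\longrightarrow\nu_C\quad\text{uniformly on }\widehat C,
\end{equation}
where $\nu_C:(\widehat C,J)\to\bP^N$ is holomorphic of degree $\deg C$. It agrees with $\phi$ at the points of $S$ which lie over vertices.

\begin{prop}\label{prop:dense}
For every coordinate subspace $Z$, the set $\phi(\cW(Z))$ is Zariski dense in $Z$.
\end{prop}

\begin{proof}
We argue by induction on $m=\dim Z$, the case $m=0$ being trivial. Let $Z'=Z\cap H_i$ have dimension $m-1$. Suppose that a nonzero form on $Z$ vanishes on $\phi(\cW(Z))$. Write it as $x_i^ac$, where $c$ does not vanish identically on $Z'$. By Lemma~\ref{lem:values}, $c$ vanishes on $\phi(\cW(Z)\setminus Z')$.

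By induction there is a point $z$ in a finite set $Z'\cap B_1\cap\cdots\cap B_{m-1}$ with $c(\phi(z))\neq0$. The set $Z\cap B_1\cap\cdots\cap B_{m-1}$ is a curve with no component in $Z'$. Let $C$ be a component through $z$. Since $F$ is separated, $C$ contains infinitely many points of $\cW(Z)\setminus Z'$. Apply \eqref{eq:nu} with a set $S$ containing a point over $z$ and points over more than $\deg c\cdot\deg C$ of them. Then $c\circ\nu_C$ has more zeros than its degree, so it vanishes identically. This contradicts $c(\phi(z))\neq0$.
\end{proof}

\subsection{The limit endomorphism}\label{subsec:limit}

\begin{prop}\label{prop:forms}
For every special hypersurface $B$, the forms $P_{B,n}$ converge to a nonzero form $P_B$. If $B_0,\ldots,B_N$ have no common point, then $P_{B_0},\ldots,P_{B_N}$ have no common zero.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:dense}, there is a finite set of vertices $z$ such that evaluation at the points $\phi(z)$ is an isomorphism on forms of degree $\deg B$. Evaluation at the points $\phi_n(z)$ converges to this isomorphism. The values of $P_{B,n}$ converge by Lemma~\ref{lem:values}, so $P_{B,n}$ converges. The limit is nonzero at $\phi(z)$ for each vertex $z\notin B$.

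For a tuple with no common point, put $R_n(B_0,\ldots,B_N):=\Res(P_{B_0,n},\ldots,P_{B_N,n})$. Suppose that both $B_0$ and $B_0'$ miss the finite set $I=B_1\cap\cdots\cap B_N$. Poisson's product formula gives
\begin{equation}\label{eq:poisson}
\frac{R_n(B_0,B_1,\ldots,B_N)^{\deg B_0'}}{R_n(B_0',B_1,\ldots,B_N)^{\deg B_0}}
=\prod_{z\in I}u_n^{B_0,B_0'}(z)^{m_n(z)},
\end{equation}
where the intersection multiplicities $m_n(z)$ are bounded by B\'ezout's theorem. By Lemma~\ref{lem:values}, the right side stays in a compact subset of $\bC^*$. So the property that $R_n$ stays away from zero is preserved when one entry of the tuple is exchanged.

Choose special hypersurfaces $A_0,\ldots,A_N$ successively so that neither $(A_0,\ldots,A_i,B_{i+1},\ldots,B_N)$ nor $(A_0,\ldots,A_i,H_{i+1},\ldots,H_N)$ has a common point. At each step $A_i$ only has to avoid a finite set. This connects $(B_0,\ldots,B_N)$ to $(H_0,\ldots,H_N)$ by exchanges. Since $R_n(H_0,\ldots,H_N)=1$, the resultant of the limit forms is nonzero.
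\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:iter}\textup{(i)}]
Let $e(B)$ be the local degree of $F$ at a general point of $B$, and put
\[
Q_{i,n}:=\prod_{B\subset F^{-1}(H_i)}P_{B,n+1}^{\,e(B)}.
\]
The $i$-th coordinate of $f_n$ is a multiple of $Q_{i,n}$. Fix $z\in F^{-1}(z_*)$. This is a vertex outside every $F^{-1}(H_i)$. Choose lifts $\xi_n\in\bC^{N+1}$ of $\phi_{n+1}(z)$ with a nonzero limit. Since $f_n(\phi_{n+1}(z))=[1:\cdots:1]$, we have
\[
f_n=\bigl[Q_{0,n}/Q_{0,n}(\xi_n):\cdots:Q_{N,n}/Q_{N,n}(\xi_n)\bigr].
\]
The sets $F^{-1}(H_i)$ have no common point. By Lemma~\ref{lem:values} and Proposition~\ref{prop:forms}, these coordinates converge to forms with no common zero. So $f_n$ converges to an endomorphism $f$ of degree $d$.

The hypersurfaces $\phi_n(D)$ converge to a hypersurface $D_\infty$, and $\Crit(f_n)$ converges to $\Crit(f)$. The map $f_n$ sends $\Crit(f_n)\cup\phi_{n+1}(D)$ into $\phi_n(D)$. Hence $f$ sends $\Crit(f)\cup D_\infty$ into $D_\infty$, and $f$ is PCF.
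\end{proof}

\section{Expansion of the limit endomorphism}\label{sec:expansion}

From now on $F$ has bounded ramification. The limit $f$ is a Thurston map with hypersurface $D_\infty$, so Section~\ref{sec:prep} applies to it.

\subsection{Bounded ramification}

\begin{lem}\label{lem:bounded}
The endomorphism $f$ has bounded ramification.
\end{lem}

\begin{proof}
We first show that no orbit of $f$ meets $\Crit(f)$ infinitely often. Let $\Crit(F)$ be the set where the local degree of $F$ exceeds one. The form $(\Jac f)\circ f^j$ is the limit of $(\Jac f_n)\circ f_{n+1,j}$. It is therefore a multiple of a product of forms $P_B$ with $B\subset F^{-j}(\Crit(F))$. Suppose that $f^j(x)\in\Crit(f)$ for infinitely many $j$. For each of them, choose $B_j\subset F^{-j}(\Crit(F))$ with $P_{B_j}(x)=0$. Since $F$ has bounded ramification, a given point lies on $B_j$ for only finitely many $j$. We can thus select $N+1$ of the $B_j$ with no common point, by lowering the dimension of the intersection at each step. This contradicts Proposition~\ref{prop:forms}.

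Let $E_j$ be the set of points $f^k(y)$ such that at least $j$ of the points $y,\ldots,f^{k-1}(y)$ are critical. By the proof of Lemma~\ref{lem:strata}, applied to $f$, each $E_j$ is a union of closures of pieces. So this decreasing sequence stabilizes at a forward invariant algebraic set $E$. If the ramification is unbounded, then $E\neq\emptyset$. By looking at the last critical point on an orbit segment, we get
\[
E=\bigcup_{i\geq1}f^i(E\cap\Crit(f)).
\]
Each component of $E$ of maximal dimension is thus the image, under a positive iterate, of such a component contained in $\Crit(f)$. There are finitely many components, so one contained in $\Crit(f)$ is periodic. This contradicts the first paragraph.
\end{proof}

\subsection{Shrinking of inverse images}

Consider any Thurston map whose iterates have local degrees at most $M$. A \emph{good ball} is a small convex ball $W$ which, together with its intersection with the marked hypersurface, is a topological cone with vertex at its center. Every point is the center of arbitrarily small good balls. A \emph{tile of level $k$} over $W$ is a component of the preimage of $W$ under the $k$-th iterate. A tile is a cone containing exactly one preimage of the center. Its degree over $W$ is therefore at most $M$.

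The next proposition is essentially due to Ueda \cite{Ueda,UedaII}, who studied strictly critically finite maps. We include a proof of the form that we need.

\begin{prop}\label{prop:expanding}
A PCF endomorphism $f$ with bounded ramification is expanding.
\end{prop}

\begin{proof}
Let $\hat f$ be a homogeneous lift of $f$ and let $\cG$ be its Green function. Thus $\cG\circ\hat f=d\,\cG$, and $v:=\cG-\log\lVert\cdot\rVert$ is a continuous function on $\bP^N$.

Let $W$ be a good ball. The intersection of all subgroups of index at most $M$ in $\pi_1(W\setminus D_\infty)$ defines a finite branched covering $\eta:\widetilde W\to W$, where $\widetilde W$ is normal and is a cone. Every tile of level $k$ over $W$ is the image of a holomorphic map $g$ on $\widetilde W$ with $f^k\circ g=\eta$. We call $g$ a \emph{lift}. Let $s$ be a holomorphic section of $\bC^{N+1}\setminus\{0\}$ near $\overline W$. Since $\widetilde W$ is simply connected, $g$ has a homogeneous representative $\hat g$ with $\hat f^k\circ\hat g=s\circ\eta$. Then $\cG\circ\hat g=d^{-k}\cG\circ s\circ\eta$. Hence the lifts form a normal family. A limit of lifts whose levels tend to infinity will be called a \emph{limit lift}; it satisfies $\cG\circ\hat g=0$. By compactness of $\bP^N$, it suffices to prove that limit lifts are constant.

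\smallskip
\emph{Step 1: for every limit lift $g$, the analytic set $\{g=\eta\}$ is discrete.}
Let $\Sigma$ be the set of points $\eta(w)$, where $w$ is a non-isolated point of such a set, for some $W$ and $g$. We claim that the membership of $y$ in $\Sigma$ can be witnessed in any good ball $W'$ containing $y$. Write $g=\lim g_i$, and let $\Omega$ be a small connected neighborhood of $w$. Then $g_i(\Omega)$ lies in a tile over $W'$, which is the image of a lift $g_i'$. Let $g'$ be a limit of the $g_i'$. For each $w_1\in\Omega$ there is $w'$ with $\eta'(w')=\eta(w_1)$ and $g'(w')=g(w_1)$. Since $\eta'$ is finite, the claim follows.

There is $r>0$ such that, for every $y$ and for unitary affine coordinates $\zeta$ centered at $y$, the set $\{\lvert\zeta\rvert\leq r\}$ lies in a good ball. Let $y=\eta(w)\in\Sigma$, and use such a ball. On $\{g=\eta\}$ we can write $\hat g=\lambda\cdot(1,\zeta\circ\eta)$ with $\lambda$ holomorphic, so that
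\[
-v\circ\eta=\log\lvert\lambda\rvert+\tfrac12\log(1+\lvert\zeta\circ\eta\rvert^2).
\]
Apply the maximum principle to $\lambda$ on a positive dimensional component through $w$. We obtain $y'\in\Sigma$ with $\lvert\zeta(y')\rvert=r$ and $v(y')\leq v(y)-\frac12\log(1+r^2)$. Since $v$ is bounded, $\Sigma$ is empty.

\smallskip
\emph{Step 2: limit lifts are constant.}
Otherwise there is a nonconstant holomorphic disk $\psi$ which lifts to $\{\cG=0\}$, so that $(f^k\circ\psi)$ is normal. Choose $k_i$ with $k_{i+1}-k_i\to\infty$ such that $\psi_i:=f^{k_i}\circ\psi$ converges to some $\psi_*$. Shrink the disk so that, for large $i$, the images of the $\psi_i$ lie in a compact subset of a good ball $W$ centered at $\psi_*(0)$.

The image of $\psi$ lies in a tile of level $k_i$. So it is contained in the image, under a lift, of $\eta^{-1}(\operatorname{im}\psi_i)$. If $\psi_*$ were constant, these sets would shrink to the vertex of $\widetilde W$, and $\psi$ would be constant by equicontinuity. Hence $\psi_*$ is nonconstant.

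The image of $\psi_i$ lies in a tile of level $k_{i+1}-k_i$, which is the image of a lift $g_i$. Let $g$ be a limit of the $g_i$. For each $t$ in the disk there is $w_i$ with $g_i(w_i)=\psi_i(t)$ and $\eta(w_i)=\psi_{i+1}(t)$. In the limit there is $w$ with $g(w)=\eta(w)=\psi_*(t)$. So $\{g=\eta\}$ is uncountable, contrary to Step~1.
\end{proof}

\section{Convergence to a conjugacy}\label{sec:conjugacy}

We know that $\phi_n$ converges at the vertices, and that it converges on curves up to isotopy. To reach the other points, we approximate them by vertices and join these vertices by paths in curves.

\subsection{Replacing chains of tiles by paths in curves}

Let $\Lambda:=H_2\cap\cdots\cap H_N$, which is a line in every $X_n$. Let $\Gamma\supset\Lambda$ be a connected finite union of one dimensional strata, and let $V\subset\Gamma$ be a finite set of vertices. An \emph{arc} is a path in $\Gamma$ which meets $S_\Gamma\cup V$ exactly at its endpoints. Fix a finite cover of $X_0$ by good balls for $F$, and consider only tiles over these balls. A \emph{chain} is a sequence of sets in which consecutive members meet.

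\begin{lem}\label{lem:shadow}
For each $m$ there is a finite set of paths in $\Gamma$, each a finite concatenation of arcs, with the following property. If two points of $F^{-j}(V)$ are joined by a chain of at most $m$ tiles of level $j$, then they are the endpoints of a lift under $F^j$ of one of these paths.
\end{lem}

\begin{proof}
Choose a base point in each nonempty set $W\cap W'\setminus D$, where $W,W'$ are balls of the cover, possibly equal. For each $W$ and each point of $V\cap W$, choose a path from a base point to that point, with interior in $W\setminus D$. Two tiles which meet share a preimage of a base point. A tile has degree at most $M$, and $\pi_1(W\setminus D)$ is finitely generated. So two preimages of base points in one tile are joined by a lift of a path from a finite list. Consequently the two given points are the endpoints of a lift of a path $\beta$ which has its interior in $U$ and belongs to a finite list independent of $j$.

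Take $n$ so that $\Gamma$ is algebraic in $X_n$. Triangulate $X_n$ so that $D$ is a subcomplex, $\Gamma$ is a full subcomplex, and the points of $S_\Gamma\cup V$ are $0$-simplices. Let $\cN$ be the open star of $\Gamma$, and let $(r_t)_{0\leq t\leq1}$ be its linear deformation retraction onto $\Gamma$. For $t<1$ the map $r_t$ preserves each open simplex, so it preserves $\cN\cap U$.

The set $\cN$ contains a general line close to $\Lambda$. By Zariski's theorem, $\pi_1(\cN\cap U)\to\pi_1(U)$ is onto. After a homotopy in $U$, which does not change the endpoints of lifts, we may assume that $\beta$ is a piecewise linear path in $\cN$. The map $(s,t)\mapsto r_t(\beta(s))$ sends $(0,1)\times[0,1)$ into $U$, so it lifts under $F^j$. The lift extends continuously to the closed square, because $F^j$ has finite fibers. For the same reason it is constant on the sides $s=0$ and $s=1$. Hence the two points are the endpoints of a lift of $r_1\circ\beta$. After its constant parts are removed, this path is a finite concatenation of arcs.
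\end{proof}

\subsection{Uniform convergence}\label{subsec:uniform}

Let $\varepsilon$ and $\varepsilon_k$ be the constants of expansion of $f$. Fix a finite cover of $\bP^N$ by good balls for $f$. We decrease $\varepsilon$ so that every set of diameter at most $\varepsilon$ lies in one of these balls. Since $f_{n,k}\to f^k$, taking Hausdorff limits gives the following for each $k$ and all large $n$:
\begin{equation}\label{eq:small}
K\text{ connected},\ \operatorname{diam}f_{n,k}(K)\leq\varepsilon\quad\Longrightarrow\quad\operatorname{diam}K\leq\varepsilon_k.
\end{equation}
Fix $\kappa$ with $\varepsilon_\kappa\leq\varepsilon/2$. After replacing $X_0$ by some $X_{n_0}$, we may assume that \eqref{eq:small} holds for $k=\kappa$ and all $n\geq0$.

For a path $\gamma$, let $\lvert\gamma\rvert$ be the least number of consecutive subpaths of diameter at most $\varepsilon$ into which it can be cut. For $j\leq n$, put
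\[
\delta_j^n(x,x'):=\min_\gamma\,\lvert\phi_{n-j}\circ F^j\circ\gamma\rvert,
\]
where $\gamma$ runs over the paths from $x$ to $x'$. This function satisfies the triangle inequality. By the choice of $\kappa$,
\begin{equation}\label{eq:half}
\delta_j^n\leq\lceil\delta_{j+\kappa}^n/2\rceil\qquad(j+\kappa\leq n).
\end{equation}

Let $a\in\cW$ be the point $H_1\cap\cdots\cap H_N$ of $\Lambda$. For $x\in\bP^N$, choose a shortest geodesic from $F^j(x)$ to $a$ and a lift of it under $F^j$ starting at $x$. Denote the endpoint of the lift by $z_j(x)\in F^{-j}(a)$.

\begin{prop}\label{prop:bound}
There is $L$ such that $\delta_j^n(x,z_j(x))\leq L$ for all $x$, all $n$, and all multiples $j\leq n$ of $\kappa$.
\end{prop}

\begin{proof}
Let $V:=\{a\}\cup F^{-\kappa}(a)$. By Proposition~\ref{prop:connected}, there is a connected finite union $\Gamma$ of one dimensional strata containing $\Lambda$ and $V$. Choose the good balls $W$ for $F$ so small that $\phi_r(W)$ has diameter at most $\varepsilon$ for $0\leq r<\kappa$.

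The shortest geodesics form an equicontinuous family. So do their lifts under $F^\kappa$, because $F^\kappa$ has finite fibers. Hence there is $m$ such that, for all $x$ and $j$, the point $x$ is joined to each of $z_j(x)$ and $z_{j+\kappa}(x)$ by a chain of at most $m$ tiles of level $j$. In particular,
\begin{equation}\label{eq:top}
\delta_j^n(x,z_j(x))\leq m\qquad\text{if }0\leq n-j<\kappa.
\end{equation}

The points $z_j(x)$ and $z_{j+\kappa}(x)$ lie in $F^{-j}(V)$. By Lemma~\ref{lem:shadow}, they are the endpoints of a lift of a concatenation of arcs, taken from a fixed finite list. Each arc $\alpha$ lifts to the normalization $\widehat C$ of a component of $\Gamma$. Apply \eqref{eq:nu} with a set $S$ containing the points over $S_\Gamma\cup V$. For the finitely many indices where $q_n$ is undefined, let it be the identity. The arc $q_{n-j}\circ\alpha$ is homotopic to $\alpha$ through arcs, and $F^j$ is a covering over $\Gamma\setminus S_\Gamma$. So we may replace $\alpha$ by $q_{n-j}\circ\alpha$ without changing the endpoints of the lift. The numbers $\lvert\phi_{n-j}\circ q_{n-j}\circ\alpha\rvert$ are bounded, by \eqref{eq:nu}. We obtain $\ell$, independent of $x,j,n$, such that $\delta_j^n(z_{j+\kappa}(x),z_j(x))\leq\ell$. Together with \eqref{eq:half}, this gives
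\[
\delta_j^n(x,z_j(x))\leq\bigl\lceil\delta_{j+\kappa}^n(x,z_{j+\kappa}(x))/2\bigr\rceil+\ell.
\]
Starting from \eqref{eq:top}, downward induction on $j$ gives the bound $L=\max(m,2\ell+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:iter}\textup{(ii)}]
Fix a multiple $j$ of $\kappa$. By Proposition~\ref{prop:bound} and \eqref{eq:small}, for all large $n$ and all $x$ we have
\[
\dist\bigl(\phi_n(x),\phi_n(z_j(x))\bigr)\leq L\varepsilon_j.
\]
The points $z_j(x)$ lie in the finite set of vertices $F^{-j}(a)$, on which $\phi_n$ converges. Since $\varepsilon_j\to0$, the sequence $(\phi_n)$ is uniformly Cauchy. Its limit $\phi$ is onto, and $\phi\circ F=f\circ\phi$ by \eqref{eq:iteration}.

Let $y\in\bP^N$ and $r>0$. For large $n$, the connected set $\phi_n^{-1}(B(y,r))$ contains $\phi^{-1}(y)$ and lies in $\phi^{-1}(B(y,2r))$. Letting $r\to0$ shows that $\phi^{-1}(y)$ is connected.
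\end{proof}

\subsection{Proof of the characterization}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{main:conj}]
For $N=1$ the theorem is contained in \cite{DH,BM}, so let $N\geq2$.

\emph{Necessity.} Let $\psi$ realize $F$. After composing with complex conjugation, we may assume that $\psi^*h=h$. The strata are defined topologically, so their images under $\psi$ are algebraic. Each return map is therefore conjugate to a rational map, and it is unobstructed by Theorem~\ref{thm:thurston}.

\emph{Sufficiency.} By Lemma~\ref{lem:separated}, Theorem~\ref{main:iter} applies. The fibers of $\phi$ are connected and $\phi(D)=D_\infty$, so it suffices to show that the fibers are finite.

Fix $y\in\bP^N$ and a multiple $j$ of $\kappa$, and let $x\in\phi^{-1}(y)$. Let $n\to\infty$ in Proposition~\ref{prop:bound}. We find that $y$ and $\phi(z_j(x))$ are joined by a chain of at most $L$ connected sets whose images under $f^j$ have diameter at most $\varepsilon$. They are thus joined by a chain of at most $L$ tiles of level $j$ for $f$.

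Let $c$ be the number of good balls in the cover for $f$, and let $M$ bound the local degrees of the iterates of $f$. The point $y$ lies in at most $c$ tiles of level $j$. Each of these tiles, and indeed any tile of level $j$, meets at most $cM$ others, since the intersection of two of the balls is connected. Each tile contains at most $M$ points of $f^{-j}(\phi(a))$, counted with multiplicity. Finally, the number of points $z\in F^{-j}(a)$ with $\phi(z)=w$ is at most the multiplicity of $w$, because the $\phi_n(z)$ are distinct solutions of $f_{n-j,j}=\phi_{n-j}(a)$ which converge to $w$.

It follows that $z_j(x)$ takes at most $K$ values as $x$ runs over $\phi^{-1}(y)$, where $K$ depends only on $c$, $M$ and $L$. Since $F$ is expanding, $z_j(x)\to x$ as $j\to\infty$. Hence $\phi^{-1}(y)$ has at most $K$ points.

\emph{Uniqueness.} Let $\psi$ realize $F$, with $\psi^*h=h$. The sets $\psi(H_i)$ are hypersurfaces of degree one with no common point. So we may assume that $\psi(H_i)=H_i$ and $\psi(z_*)=[1:\cdots:1]$. Start the iteration from the complex structure pulled back by $\psi$, in place of $X_0$. This iteration is constant and equal to $\psi$. The limits in Lemma~\ref{lem:values} are computed from the limit structures on marked curves. These come from the unique fixed points of Theorem~\ref{thm:thurston}, so they do not depend on the starting structure. Thus $\psi=\phi$ at every vertex. The vertices are dense, since $z_j(x)\to x$, and so $\psi=\phi$.
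\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Example: symmetric products}

Let $G$ be a Thurston map of $\bP^1$ with a finite invariant marked set $P$ of at least $N+1$ points. It induces a map $F=\Sym^NG$ of $\Sym^N\bP^1=\bP^N$. Let $D$ be the union of the discriminant and of the hyperplanes of divisors which contain a point of $P$. Any $N+1$ of these hyperplanes are independent, so $F$ is a Thurston map in suitable coordinates. Its periodic special curves consist of the divisors $jx+E$, with $j$ and $E$ fixed. Its return maps are therefore iterates of $G$. If $G$ is expanding with bounded ramification, then so is $F$. Since such a map $G$ can be obstructed or not, both cases of Theorem~\ref{main:conj} occur in every dimension.

\subsection{Example: composition with a Latt\`es map}

Let $E$ be an elliptic curve. Write $\bP^1=E/\pm1$, and let $P$ be the image of the $2$-torsion. The formula $A\{x,y\}:=\{x+y,x-y\}$ defines a Latt\`es map of $\Sym^2\bP^1=\bP^2$. Let $G$ be a branched covering of $\bP^1$ with critical values in $P$. Assume that $G$ fixes each point of $P$ with local degree one and has a point of local degree at least three. Put
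\[
F:=A\circ\Sym^2G.
\]
This is a Thurston map, where $D$ is the union of the conic $\Delta$ of double points and of the four lines $T_v=\{\{x,v\}\mid x\in\bP^1\}$, $v\in P$. It sends $\Delta$ to $T_0$ and each $T_v$ to $\Delta$. So $\{\Delta,T_0\}$ is the only cycle of special curves. The return map on $\Delta$ is $G\circ[2]\circ G$, where $[2]$ is induced by doubling on $E$, and it is not Euclidean.

Every critical point of $F$ enters $\Delta\cup T_0$ within two steps. A critical point on $\Delta\cup T_0$ is sent to a pair of points of $P$. Such a pair reaches the non-critical fixed point $\{0,0\}$ within two more steps. Hence $F$ has bounded ramification. By Theorem~\ref{main:iter}, if the return maps on $\Delta$ and $T_0$ are unobstructed, then $F$ is semiconjugate to a PCF endomorphism of $\bP^2$ of degree $2\deg G$.

\begin{thebibliography}{99}

\bibitem{BM} M. Bonk and D. Meyer, \emph{Expanding Thurston maps}, Math. Surveys Monogr., vol.~225, Amer. Math. Soc., 2017.

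\bibitem{BCT} X. Buff, G. Cui and L. Tan, \emph{Teichm\"uller spaces and holomorphic dynamics}, Handbook of Teichm\"uller theory, vol.~IV, Eur. Math. Soc., 2014, pp.~717--756.

\bibitem{DH} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem{DLTW} T. Dupuy, A. Levy, T. Tucker and Z. Wang, \emph{PCF all the way down}, arXiv:2611.06106.

\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{Critically finite rational maps on $\mathbb{P}^2$}, Contemp. Math. \textbf{137} (1992), 245--260.

\bibitem{Fox} R. H. Fox, \emph{Covering spaces with singularities}, Algebraic geometry and topology, Princeton Univ. Press, 1957, pp.~243--257.

\bibitem{GTV} T. Gauthier, J. Taflin and G. Vigny, \emph{Sparsity of postcritically finite maps of $\mathbb{P}^k$ and beyond: a complex analytic approach}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{143} (2026), 1--96.

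\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GR} H. Grauert and R. Remmert, \emph{Komplexe R\"aume}, Math. Ann. \textbf{136} (1958), 245--318.

\bibitem{HP} P. Ha\"{\i}ssinsky and K. M. Pilgrim, \emph{Coarse expanding conformal dynamics}, Ast\'erisque \textbf{325} (2009).

\bibitem{Koch} S. Koch, \emph{Teichm\"uller theory and critically finite endomorphisms}, Adv. Math. \textbf{248} (2013), 573--617.

\bibitem{Le} V. T. Le, \emph{Periodic cycles of post-critically finite endomorphisms are either super-saddle or repelling}, arXiv:2611.35828.

\bibitem{LPZ} Z. Li, P. Pankka and H. Zheng, \emph{Rigidity and quasisymmetric uniformization of Thurston-type maps}, arXiv:2501.00434.

\bibitem{Mum} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{9} (1961), 5--22.

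\bibitem{Rees} M. Rees, \emph{A partial description of parameter space of rational maps of degree two, I}, Acta Math. \textbf{168} (1992), 11--87.

\bibitem{Shi} M. Shishikura, \emph{On a theorem of M. Rees for matings of polynomials}, The Mandelbrot set, theme and variations, Cambridge Univ. Press, 2000, pp.~289--305.

\bibitem{SZ} R. Sun and S. Zhao, \emph{Postcritically finite endomorphisms II: algebraic core and Fatou sets}, arXiv:2610.12246.

\bibitem{Ueda} T. Ueda, \emph{Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. \textbf{8} (1998), 319--334.

\bibitem{UedaII} T. Ueda, \emph{Critically finite maps on projective spaces (II)}, RIMS K\^oky\^uroku \textbf{1762} (2011).

\end{thebibliography}
\end{document}
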